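\documentclass[onefignum,onetabnum]{siamart220329}
\usepackage{amsmath,amssymb,algorithmic}
\newsiamremark{remark}{Remark}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\title{A multilevel Chebyshev--Jackson SVDsolver for computing $k$ singular triplets with bit complexity almost linear in $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\headers{A multilevel Chebyshev--Jackson SVDsolver}{}

\begin{document}
\maketitle

\begin{abstract}
Known solvers for $k$ singular triplets of a large sparse $m\times n$ matrix orthogonalize $k$ long vectors. This costs as much as a dense matrix product and dominates the work when $k$ is large. We prove that this cost can be removed in finite precision arithmetic. If a matrix-vector product costs $T\geq m+n$, then $k$ dominant singular triplets with backward error $\varepsilon$ and loss of orthogonality $\delta$ can be computed in $k^{1+o(1)}T/\varepsilon$ bit operations, up to factors polylogarithmic in $(m+n)/(\varepsilon\delta)$. No gap or conditioning assumption is made. In particular, for $\varepsilon=n^{-o(1)}$, a complete SVD or symmetric eigendecomposition of an $n\times n$ matrix with $n^{1+o(1)}$ nonzero entries takes $n^{2+o(1)}$ bit operations, and this exponent is optimal. The same cost per vector gives an orthonormal basis of an exact interior invariant subspace to forward error $\delta$. The solver is randomized. It replaces QR decompositions by Chebyshev--Jackson spectral projectors of augmented matrices, applied on a sequence of levels whose dimensions decrease almost as fast as their costs per vector increase.
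\end{abstract}

\section{Introduction}
Let $A\in\mathbb{R}^{m\times n}$, $m\geq n$, be scaled so that its singular values satisfy $1\geq\sigma_1\geq\cdots\geq\sigma_n\geq0$. We study the complexity of the following truncated singular value decomposition (SVD) problem: Given $1\leq k\leq n$ and $\varepsilon,\delta\in(0,\frac14]$, compute a diagonal $\hat\Sigma\in\mathbb{R}^{k\times k}$ and matrices $\hat U\in\mathbb{R}^{m\times k}$, $\hat V\in\mathbb{R}^{n\times k}$ for which there exist $E$ and column orthonormal $U,V$ with
\begin{equation}\label{problem}
\begin{cases}
(\hat\Sigma,U,V)\mbox{ consists of $k$ dominant singular triplets of }A+E,\\
\|E\|\leq\varepsilon,\quad \|\hat U-U\|\leq\delta,\quad\|\hat V-V\|\leq\delta.
\end{cases}
\end{equation}
For $k=n$, this is a complete thin SVD $A+E=U\hat\Sigma V^T$. Put $N=m+n$, and let $T\geq N$ be the cost of multiplying a vector by $A$ and by $A^T$. For a sparse matrix, $T=O(\mathrm{nnz}(A)+N)$.

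The cost of an iterative solver has two parts. The matrix-vector products contribute a multiple of $kT$. Orthogonalization and Rayleigh--Ritz projection contribute a multiple of $Nk^2$, or of $Nk^{\omega-1}$ with fast matrix multiplication of exponent $\omega$. The second part occurs in randomized subspace iteration \cite[section 6.2]{hmt}, block Krylov iteration \cite{mm} and LazySVD \cite{al}. In the finite precision analysis of Kacham and Woodruff \cite{kw}, it is the dimension times a polynomial in $k$. For a sparse square matrix and $k$ proportional to $n$, it makes these bounds no better than the $n^{\omega+o(1)}$ bit operations of dense solvers \cite{bgks,shah,sml}, even for constant $\varepsilon$. With the recently announced bound $\omega\leq9/4$ \cite{omega}, this still exceeds the size $n^2$ of the output by a power of $n$.

Is the second part necessary? The question has to be asked for bit complexity. In exact arithmetic the Lanczos recurrence supplies orthogonal vectors at no extra cost, but rounding errors destroy their orthogonality. For sparse linear systems, the corresponding gap between exact arithmetic and bit complexity was narrowed by Peng and Vempala \cite{pv} and recently closed by Kelner \cite{kelner}. For the SVD, the closest results avoid the dense work by asking for less. Frostig et al.\ \cite{fmms} apply a spectral projector without computing a basis of its range, and Musco et al.\ \cite{mnsuw} compute a histogram of the singular values without the vectors. The orthogonalization-free projection of Xu et al.\ \cite{xu} does return vectors, but it solves a dense projected eigenproblem. To our knowledge, it has remained open whether \eqref{problem} can be solved for all $k$ at a cost almost linear in $k$, even when $\varepsilon$ is fixed and $A$ is an orthogonal projector.

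We answer this question affirmatively. Let $\ell=\log(N/(\varepsilon\delta))$. We will prove that \eqref{problem} can be solved, with probability at least $1-\delta$, in
\begin{equation}\label{main}
\chi_k\,\frac{kT}{\varepsilon}\ \mbox{ bit operations},\qquad
\chi_k=\ell^{O(1)}\exp\Bigl(O\bigl(\sqrt{\log(2k)\log\ell}\,\bigr)\Bigr),
\end{equation}
using words of $O(\ell^2)$ bits. For every $\gamma\in(0,1)$ we have $\chi_k\leq k^{\gamma}\ell^{O(1/\gamma)}$. The output has $kN$ entries, so \eqref{main} is optimal up to the factor $\chi_k$ when $T=O(N)$ and $\varepsilon$ is fixed. We will also prove that an orthonormal basis of an interior invariant subspace of a symmetric matrix can be computed to forward error $\delta$ at the same cost per vector. In that result, $\varepsilon$ only measures how far the solver may move the ends of the interval.

Our starting point is the CJ-FEAST SVDsolverA of Jia and Zhang \cite{jz}. They approximate a spectral projector of the augmented matrix
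\begin{equation}\label{aug}
S_A=\begin{bmatrix}0&A^T\\A&0\end{bmatrix}
\end{equation}
by a Chebyshev--Jackson (CJ) series, whose values stay in $[0,1]$, and they take the right and left singular subspaces from the upper and lower parts of the filtered vectors. We use this construction for two purposes. Applied to $S_A$, it separates the singular values, as in \cite{jz}. Applied to the augmented matrix of an implicitly given block of filtered vectors, it \emph{orthonormalizes} the block by matrix-vector products alone.

The second use is cheap only if the block has somewhat fewer columns than the dimension of the desired subspace, so it always leaves a remainder. Our main contribution is a multilevel scheme that exhausts the remainder without losing a power of $k$. The scheme also sharpens the filters of $S_A$ from level to level, which is why it needs no spectral gap.

In \Cref{sec:review}, we discuss the cost of the CJ-FEAST SVDsolverA and fix the computational model. \Cref{sec:framework} presents the multilevel framework, and \Cref{sec:cj} constructs the filters. In \Cref{sec:orth}, we detail the orthonormalization and bound its cost. We apply it to invariant subspaces in \Cref{sec:inv} and to problem \eqref{problem} in \Cref{sec:svd}. \Cref{sec:comp} compares the result with earlier bounds, and \Cref{sec:concl} concludes.

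We write $\|\cdot\|$ and $\|\cdot\|_F$ for the 2-norm and the Frobenius norm, $\preceq$ for the semidefinite order, and $S_B$ for the matrix \eqref{aug} formed from $B$. The notation $\Ot(\cdot)$ hides factors $\ell^{O(1)}$. All implied constants are absolute.

\section{The cost of the CJ-FEAST SVDsolverA and the computational model}\label{sec:review}

\subsection{The cost of orthogonalization}
With subspace dimension $p$ and series degree $d$, one iteration of the solver in \cite{jz} uses $O(dp)$ matrix-vector products. Its QR decompositions and projected SVD use $O(Np^2)$ further flops. Spectrum slicing \cite{scs} reduces $p$ by dividing the interval, but it does not help when most of the singular values form one tight cluster.

Consider the extreme case, in which we can apply an orthogonal projector $P$ of rank $r$ and want an orthonormal basis of its range. For a Gaussian $\Omega$ with $r$ columns, the orthogonal polar factor of $P\Omega$ is such a basis. However, the condition number of $P\Omega$ is typically of order $r$, and a polynomial iteration then spends about $r$ products on each of the $r$ columns. With only $(1-\eta)r$ columns, the condition number drops to about $1/\eta$. Thus a remainder of dimension $\eta r$ is left, and its projector is about $1/\eta$ times as expensive to apply as $P$. The product of dimension and cost is nearly unchanged, and our solver rests on this balance.

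\subsection{The computational model}
Set
\[
\nu=c_0\ell,\qquad \tau=\exp(-c_1\ell^2),
\]
where first $c_0$ and then $c_1$ are chosen as sufficiently large constants. Numbers are fixed point words of $O(\ell^2)$ bits, long enough that rounding a vector changes it by at most $\tau$. An \emph{operation} is an arithmetic operation on words, an evaluation of an elementary function to word precision, or the drawing of a random word. It takes $\ell^{O(1)}$ bit operations, and \emph{cost} means the number of operations.

A \emph{routine} for a matrix $M$ with \emph{accuracy} $\tau'$ maps a vector $x$ to a vector $y$ with
\[
\|y-Mx\|\leq\tau'\max\{1,\|x\|\}.
\]
The error need not depend linearly on $x$. We assume only that $A$ and $A^T$ have routines of accuracy $\tau$ and cost $T$.

We call an event \emph{likely} if it fails with probability at most $(N\nu/\varepsilon)^{O(1)}e^{-\nu}$. Each random step below uses fresh random bits, and its analysis is conditional on the success of the earlier steps. There are $(N\nu/\varepsilon)^{O(1)}$ such steps. Hence, for large $c_0$, they all succeed with probability at least $1-\delta$.

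\section{The framework of the multilevel orthonormalization}\label{sec:framework}
If the spectrum has no gap, the spectral projector itself is expensive to apply. We work with approximations that are exact except on a subspace of small dimension.

\begin{definition}\label{def:graded}
Let $\cS$ be a subspace of a Euclidean space of dimension at most $N$, with orthogonal projector $P$. A \emph{graded family} for $\cS$ with costs $(\Gamma,\Gamma_0)$, $\Gamma_0\geq N$, provides for every $\Delta\geq\frac12$ a routine of cost at most $\Gamma/\Delta+\Gamma_0$ for a symmetric matrix $F$ with
\begin{equation}\label{graded}
0\preceq F\preceq P,\qquad \rank(P-F)\leq\Delta.
\end{equation}
The routines are required to be $O(1)$ layers deep in the sense of \Cref{lem:precision} below.
\end{definition}

Relation \eqref{graded} implies $F=PF$, and $F=P$ when $\Delta=\frac12$. \Cref{alg:frame} computes $k$ orthonormal vectors in $\cS$ from such a family. Its parameters $\eta,r_*$ and its random matrices are specified in \Cref{sec:orth}.

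\begin{algorithm}
\caption{Multilevel orthonormalization.}\label{alg:frame}
\begin{algorithmic}[1]
\REQUIRE{A graded family for $\cS$, the dimension $r$ of $\cS$, and $1\leq k\leq r$.}
\ENSURE{$k$ orthonormal vectors in $\cS$.}
\STATE{Set $j=0$, $R_0=I$, $r_0=r$ and $k_0=k$.}
\WHILE{$k_j>0$ and $r_j\geq r_*$}
\STATE{Take $F_j$ with $\Delta=\eta r_j$, and set $s_j=\min\{k_j,\lfloor(1-3\eta)r_j\rfloor\}$.}
\STATE{Draw a sparse $\Omega_j$ with $s_j$ columns. Build routines for the orthogonal polar factor $W_j$ of $R_jF_j\Omega_j$ and for $R_{j+1}=R_j-W_jW_j^T$.}
\STATE{Output the columns of $W_j$. Set $r_{j+1}=r_j-s_j$, $k_{j+1}=k_j-s_j$ and $j\leftarrow j+1$.}
\ENDWHILE
\STATE{If $k_j>0$, draw a dense $\Omega$ with $k_j$ columns, form $R_jP\Omega$, and output its orthogonal polar factor.}
\end{algorithmic}
\end{algorithm}

The vectors that have been output are never used again. Later levels apply $W_jW_j^T$ through its routine, which calls the routines for $R_j$, $F_j$ and $\Omega_j$.

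\section{The Chebyshev--Jackson filters and their accuracy}\label{sec:cj}
For $z\in(-1,1)$, let $h_z$ be the indicator function of $(z,1]$. Its CJ series of degree $d$ is $\phi_d=\sum_{j=0}^d\rho_{j,d}b_jT_j$, where the $T_j$ are the Chebyshev polynomials,
\begin{gather*}
b_0=\frac{\arccos z}{\pi},\qquad b_j=\frac{2\sin(j\arccos z)}{\pi j}\quad(j\geq1),\\
\rho_{j,d}=\frac{(d+2-j)\cos j\vartheta+\cot\vartheta\,\sin j\vartheta}{d+2},\qquad \vartheta=\frac{\pi}{d+2}.
\end{gather*}
The function $\phi_d(\cos\theta)$ is the convolution of $h_z(\cos\theta)$ with the Jackson kernel $J_d(u)=\frac1{2\pi}(1+2\sum_{j=1}^d\rho_{j,d}\cos ju)$. This kernel is a probability density on $[-\pi,\pi]$, and $\int J_d(u)\cos u\,du=\rho_{1,d}=\cos\vartheta$; see \cite{kpm}. In particular, $0\leq\phi_d\leq1$ on $[-1,1]$.

The balance described in \Cref{sec:review} requires degree $\Ot(1/w)$ for a transition of width $w$, whereas the pointwise estimate used in \cite{jz} leads to degree $w^{-4/3}$. We therefore use the CJ series only to reach the error $\frac14$, and then apply McWeeny's purification polynomial \cite{mcweeny}. Composing a Jackson approximation with an amplifying polynomial is an idea from \cite{dgjsv}.

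\begin{theorem}\label{thm:filter}
Let $x<y$ and $w=\min\{1,y-x\}\geq e^{-O(\ell)}$. There is a function $\psi_{x,y}:[-1,1]\to[0,1]$, equal to $0$ for $\lambda\leq x$ and to $1$ for $\lambda\geq y$, with the following property. If a symmetric $M$ of order at most $2N$ with $\|M\|\leq1$ has a routine of cost $C$ and accuracy $\tau'\in[\tau,\sqrt\tau]$, then $\psi_{x,y}(M)$ has a routine of cost $\Ot((C+N)/w)$ and accuracy $(w^{-1}\log\tau^{-1})^{O(1)}\tau'$.
\end{theorem}

\begin{proof}
Let $z=(x+y)/2$. If $z\geq1$ take $\psi_{x,y}=0$, and if $z\leq-1$ take $\psi_{x,y}=1$. Otherwise let $d=\lceil20/w\rceil$. If $\lambda=\cos\theta$ and $|\lambda-z|\geq w/2$, then $h_z(\cos(\theta-u))=h_z(\lambda)$ for $|u|<w/2$. Markov's inequality gives
\[
|\phi_d(\lambda)-h_z(\lambda)|\leq\int_{w/2\leq|u|\leq\pi}J_d(u)\,du
\leq\frac{1-\cos\vartheta}{1-\cos(w/2)}\leq\frac{\pi^4}{(d+2)^2w^2}\leq\frac14.
\]
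The polynomial $g(v)=3v^2-2v^3$ maps $[0,1]$ into itself and satisfies $g(v)\leq3v^2$ and $g(1-v)=1-g(v)$ there. Let $\varphi$ be $\phi_d$ followed by $i$ applications of $g$, where $i$ is the least integer with $2^i\geq4\log\tau^{-1}$. Then $\varphi$ takes values in $[0,1]$, and outside $(x,y)$ it differs from $h_z$ by at most $(3/4)^{2^i}\leq\tau$. Define $\psi_{x,y}=\varphi$ on $(x,y)$ and $\psi_{x,y}=h_z$ elsewhere. The routine evaluates $\varphi(M)$, which takes $3^id=\Ot(1/w)$ calls to $M$ and a proportional number of vector operations.

Let $v$ be the input and $a=\max\{1,\|v\|\}$. An error $e$ made in the three-term recurrence for $T_j(M)v$ becomes $U_l(M)e$ after $l$ more steps. Here $U_l$ is the Chebyshev polynomial of the second kind, so $\|U_l(M)\|\leq l+1$. By induction, the computed vectors have norm at most $2a$, each local error is $O(\tau'a)$, and each accumulated error is $O(d^2\tau'a)$. Hence $\phi_d(M)$ is applied with accuracy $O(d^3\tau')$. Each composition with $g$ combines three applications of a matrix of norm at most one and loses a constant factor. Since $i=O(\log\log\tau^{-1})$ and $|\varphi-\psi_{x,y}|\leq\tau$, the stated accuracy follows.
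\end{proof}

For $x_1<x_2\leq x_3<x_4$, the difference $\psi_{x_1,x_2}-\psi_{x_3,x_4}$ takes values in $[0,1]$, equals one on $[x_2,x_3]$, and vanishes outside $(x_1,x_4)$. The next lemma accounts for the rounding errors in all our routines.

\begin{lemma}\label{lem:precision}
Call each of the following constructions a \emph{layer}: adding or multiplying two matrices of norm $e^{O(\ell)}$, forming an augmented matrix, extracting a block, and applying \Cref{thm:filter}. If $c_1$ is large enough, every routine built by $O(\ell)$ nested layers from routines of accuracy $\tau$ has accuracy $\sqrt\tau$. On inputs of norm $e^{O(\ell)}$, it needs only words of $O(\ell^2)$ bits.
\end{lemma}

\begin{proof}
If $M_1$ and $M_2$ have routines of accuracy $\tau'\leq1$, their composition has accuracy $(\|M_1\|+\|M_2\|+1)\tau'$. Together with \Cref{thm:filter}, this shows that a layer loses at most a factor $(c_1e^\ell)^{O(1)}$. The total loss is $\exp(O(\ell^2+\ell\log c_1))$, which is at most $\tau^{-1/2}$ for large $c_1$. Each layer enlarges the vectors passed to its subroutines by at most $e^{O(\ell)}$, so all intermediate norms are $e^{O(\ell^2)}$.
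\end{proof}

All routines below are $O(\ell)$ layers deep. We can therefore reason about the exact matrices that they represent. The following identity turns the filter into an orthonormalization procedure.

\begin{lemma}\label{lem:polar}
Let $B$ have full column rank and singular values in $[\gamma,1]$, where $\gamma\geq e^{-O(\ell)}$, and let $W=B(B^TB)^{-1/2}$. Then
\begin{equation}\label{polar}
2\psi_{0,\gamma}(S_B)=\begin{bmatrix}I&W^T\\W&WW^T\end{bmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
Let $B=X\Sigma Y^T$ be a thin SVD, so that $W=XY^T$. The positive eigenvalues of $S_B$ lie in $[\gamma,1]$, and the columns of $[Y^T,X^T]^T/\sqrt2$ are orthonormal eigenvectors for them. Thus $\psi_{0,\gamma}(S_B)$ is the orthogonal projector onto their span.
\end{proof}

\begin{remark}
Identity \eqref{polar} is a form of the classical relation between the sign function and the polar decomposition \cite{higham}. Its polynomial version also underlies the singular vector transformation in \cite{gslw}.
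\end{remark}

We count eigenvalues with Hutchinson's estimator \cite{hutch}.

\begin{lemma}\label{lem:trace}
Let $0\preceq M\preceq I$ of order at most $N$ have a routine of cost $C\geq N$ and accuracy $\sqrt\tau$. The following computations are likely to succeed.
\begin{enumerate}
\item[\rm(i)] At cost $\Ot(C)$, find $\theta$ with $\tr M\leq\theta\leq2\tr M+\frac38$.
\item[\rm(ii)] For $e^{-O(\ell)}\leq\xi\leq1$, find $\tr M$ to within $\xi$ at cost $\Ot((1+\tr M)C/\xi^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a vector $z$ of independent random signs, $z^TMz$ has mean $\tr M$ and variance at most $2\|M\|_F^2\leq2\min\{\tr M,(\tr M)^2\}$. By Chebyshev's inequality, an average of $72$ samples is within $\frac13\tr M$ of $\tr M$ with probability at least $\frac34$. The median of $O(\nu)$ such averages has this property with probability at least $1-e^{-\nu}$. The computed median $a$ has an additional error of at most $\frac18$, so $\theta=\frac32(a+\frac18)$ proves (i). For (ii), first compute $\theta$. Then repeat the argument with averages of $\lceil32(1+\theta)/\xi^2\rceil$ samples, allowing $\xi/2$ for sampling and $\xi/2$ for rounding.
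\end{proof}

\section{A detailed multilevel orthonormalization}\label{sec:orth}

\subsection{Sparse test matrices and one level}
The matrix $\Omega_j$ is applied inside every call to $W_j$, so it must be sparse. We use two known results to show that it behaves like a Gaussian matrix.

The first is the spectrum universality theorem of Brailovskaya and van Handel \cite[Theorem 2.6]{bvh}. Let $X=Z_0+\sum_iZ_i$ be self-adjoint of order $d$, with $Z_0$ deterministic and the $Z_i$ independent, self-adjoint and centered. Let $X_G$ be the Gaussian matrix whose entries have the same means and covariances. Suppose that
\[
\sup_{\|x\|=\|y\|=1}\mathbb{E}|\langle x,(X-Z_0)y\rangle|^2\leq a_1^2,\quad
\|\mathbb{E}(X-Z_0)^2\|\leq a_2^2,\quad \|Z_i\|\leq a_3\ \ (i\geq1).
\]
Then, for any coupling and with probability at least $1-de^{-\nu}$, the Hausdorff distance between the spectra of $X$ and $X_G$ is
\begin{equation}\label{bvh}
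O\bigl(a_1\nu^{1/2}+a_3^{1/3}a_2^{2/3}\nu^{2/3}+a_3\nu\bigr).
\end{equation}

The second is the Chevet--Gordon inequality \cite{gordon}. If $\|M\|\leq1$, $G$ is a standard Gaussian matrix with $s$ columns and $g$ is a standard Gaussian vector, then
\begin{equation}\label{gordon}
\mathbb{E}\|Mg\|-\sqrt s\leq\mathbb{E}\min_{\|y\|=1}\|MGy\|\leq\mathbb{E}\|MG\|\leq\mathbb{E}\|Mg\|+\sqrt s.
\end{equation}

Chenakkod et al.\ \cite{cddr} used universality to analyze sparse embeddings whose dimension is slightly larger than that of the subspace. We follow their approach, but need a dimension that is slightly smaller.

\begin{lemma}\label{lem:sparse}
There is a constant $c_2\geq1$ with the following property. Let $M$ be square of order at most $N$ with $\|M\|\leq1$, and let $\mu=\|M\|_F^2$, $0<\eta\leq\frac1{16}$ and $1\leq s\leq(1-\eta)^2\mu$. Let $\Omega$ have $s$ columns and independent entries, equal to $\pm q^{-1/2}$ with probability $q/2$ each and to zero otherwise. If $q\mu\geq c_2\nu^4\eta^{-6}$, then it is likely that all $s$ singular values of $M\Omega$ lie in $[\frac12\eta\sqrt\mu,\,2\sqrt\mu]$.
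\end{lemma}

\begin{proof}
Put $B=M\Omega/\sqrt\mu$ and $B_G=MG/\sqrt\mu$. The variance of $\|Mg\|$ is at most one by the Gaussian Poincar\'e inequality, so $\sqrt\mu-1\leq\mathbb{E}\|Mg\|\leq\sqrt\mu$. The extreme singular values of $MG$ are $1$-Lipschitz functions of $G$, and $(1+\sqrt{2\nu})/\sqrt\mu\leq\eta/10$ for large $c_2$. Therefore, \eqref{gordon} and Gaussian concentration show that the singular values of $B_G$ lie in $[0.9\eta,\,2-0.9\eta]$ with probability at least $1-2e^{-\nu}$.

To keep the zero eigenvalues of $S_B$ apart from the small singular values, put $\gamma=\eta/10$ and
\[
X=\begin{bmatrix}\gamma I_s&B^T\\B&-\gamma I\end{bmatrix}.
\]
Its positive eigenvalues are $(\gamma^2+\sigma_i(B)^2)^{1/2}$, $i=1,\ldots,s$, and the others are at most $-\gamma$. The same holds for $X_G$, with $B_G$ in place of $B$. Each entry of $\Omega$ contributes one independent summand to $X$. Moreover,
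\[
\mathbb{E}B^TB=I,\qquad \mathbb{E}BB^T=\frac s\mu MM^T,\qquad
\mathbb{E}|\langle x,By\rangle|^2\leq\frac{\|x\|^2\|y\|^2}{\mu}.
\]
Hence we may take $a_1=2/\sqrt\mu$, $a_2=1$ and $a_3=(q\mu)^{-1/2}$, and \eqref{bvh} is at most $\gamma$ for large $c_2$. Every positive eigenvalue of $X$ is then within $\gamma$ of an eigenvalue of $X_G$, which must be positive too. It follows that $0.9\eta-2\gamma\leq\sigma_i(B)\leq2-0.9\eta+2\gamma$, which proves the assertion.
\end{proof}

Define $r_*(\eta)=4c_2\nu^4\eta^{-6}$.

\begin{lemma}\label{lem:level}
Let $M,\mu,\eta,s$ be as in \Cref{lem:sparse}, with $\eta\geq e^{-O(\ell)}$. Suppose that $M$ and $M^T$ have routines of cost $C$, and that we know a number $r\geq r_*(\eta)$ with $r/4\leq\mu\leq r$. After a setup of cost $O(Ns)$, it is likely that we obtain routines for $W$ and $WW^T$ of cost
\[
\Ot\bigl(\eta^{-1}(C+Nr_*(\eta))\bigr),
\]
where $W$ has $s$ orthonormal columns in the range of $M$. The construction adds $O(1)$ layers.
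\end{lemma}

\begin{proof}
Write $r_*=r_*(\eta)$. Let $q\leq1$ be the least integer power of $4$ with $q\geq r_*/r$, and draw $\Omega$ as in \Cref{lem:sparse}. Then $q\mu\geq r_*/4$, so that lemma applies. The expected number of nonzero entries of $\Omega$ is at most $Nsq\leq4Nr_*$. By Chernoff's bound, their number is likely to be at most $8Nr_*$.

Let $\zeta\in[2\sqrt r,4\sqrt r)$ be a power of two, and put $B=M\Omega/\zeta$. The singular values of $B$ lie in $[\eta/16,1]$, and $S_B$ has a routine of cost $O(C+Nr_*)$. Apply \Cref{thm:filter} to $\psi_{0,\eta/16}(S_B)$ and take the two lower blocks of \eqref{polar}.
\end{proof}

\subsection{The cost of all levels}
In \Cref{alg:frame}, let $\eta$ be the largest power of two with
\begin{equation}\label{eta}
\eta\leq\tfrac1{16}\exp\bigl(-\sqrt{\log(2k)\log\ell}\,\bigr),
\end{equation}
let $r_*=r_*(\eta)$, and carry out step 4 by \Cref{lem:level}.

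\begin{theorem}\label{thm:basis}
Suppose that $\cS$ has known dimension $r$ and a graded family with costs $(\Gamma,\Gamma_0)$. For $1\leq k\leq r$, it is likely that \Cref{alg:frame} computes $k$ orthonormal vectors of $\cS$, each to within $\delta/(2N)$, at cost
\begin{equation}\label{basiscost}
\chi_k(\Gamma+k\Gamma_0).
\end{equation}
\end{theorem}

\begin{proof}
We first verify the loop. Suppose inductively that $[W_0,\ldots,W_{j-1}]$ has orthonormal columns in $\cS$. Let $\cS_j$ be the orthogonal complement of these columns in $\cS$. It has dimension $r_j$ and projector $P_j=R_jP$. The matrix $M_j=R_jF_j=P_jF_j$ has norm at most one, and its range lies in $\cS_j$. Furthermore, $M_j^Tx=x$ on $\cS_j\cap\ker(P-F_j)$, a subspace of dimension at least $(1-\eta)r_j$. Hence
\[
(1-\eta)r_j\leq\|M_j\|_F^2\leq r_j,\qquad
s_j\leq(1-\eta)^3r_j\leq(1-\eta)^2\|M_j\|_F^2.
\]
Since $\Omega_j$ is independent of $M_j$, \Cref{lem:level} applies with the number $r_j$. It gives $s_j$ orthonormal columns in $\cS_j$, which completes the induction.

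Unless level $j$ produces the last of the $k$ vectors, we have
\begin{equation}\label{shrink}
r_{j+1}=\lceil3\eta r_j\rceil\leq4\eta r_j,
\end{equation}
because $\eta r_j\geq\eta r_*\geq1$. If $r>2k$, then $\lfloor(1-3\eta)r\rfloor\geq k$ and the loop runs at most once. In every case, therefore, the number $L$ of levels satisfies
\begin{equation}\label{levels}
L\leq1+\frac{\log(2k)}{\log(1/(4\eta))}\leq1+\sqrt{\frac{\log(2k)}{\log\ell}}.
\end{equation}
Thus \Cref{lem:precision} applies, and each column of $W_j$ is computed to within $\sqrt\tau$.

Next we specify step 7, where $s=k_L\leq r_L<r_*$. Let $D\in[e^\nu,2e^\nu)$ be a power of two, and draw the entries of $\Omega$ independently and uniformly from $\{1/D,2/D,\ldots,1\}$. Put $Z=P_L\Omega$, so that $\|Z\|\leq N$. Fix all columns of $\Omega$ except one, say $y$, and choose a unit vector $x\in\cS_L$ orthogonal to the other columns of $Z$. Some entry of $x$ has modulus at least $N^{-1/2}$. Varying the corresponding entry of $y$ shows that $|x^Ty|<1/(2D\sqrt N)$ has probability at most $1/D$. It is thus likely that each column of $Z$ has distance at least $1/(2D\sqrt N)$ from the span of the others. In that case $\sigma_{\min}(Z)\geq1/(2DN)$.

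Starting from $X=Z/N$, run the Newton--Schulz iteration $X\leftarrow X(3I-X^TX)/2$. It preserves the polar factor and maps a singular value $v\in(0,1]$ to $v'=v(3-v^2)/2\in(0,1]$. We have $v'\geq\frac{11}8v$ for $v\leq\frac12$, and always $1-v'\leq\frac32(1-v)^2$. Hence $O(\ell)$ steps reach the polar factor to within $\delta/(4N)$. The iteration map is $8$-Lipschitz on $\|X\|\leq2$, so the rounding errors total at most $e^{O(\ell)}\sqrt\tau\leq\delta/(4N)$.

It remains to count the cost. By \Cref{lem:level} and \Cref{def:graded}, there is a $K=\ell^{O(1)}$, $K\geq1$, such that the routines for $W_j$ and $R_{j+1}$ cost at most $C_{j+1}$, where
\begin{equation}\label{recur}
C_0=0,\qquad C_{j+1}=\frac K\eta\Bigl(C_j+\frac{\Gamma}{\eta r_j}+r_*\Gamma_0\Bigr).
\end{equation}
Level $j$ costs $O(s_jC_{j+1})$. Step 7, if it is needed, costs
\begin{equation}\label{last}
O\bigl(r_LC_L+r_*(\Gamma+\Gamma_0)+\ell Nr_*^2\bigr).
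\end{equation}
Since $r_*=(\ell/\eta)^{O(1)}$, bound \eqref{basiscost} follows from \eqref{last} when $L=0$. If $L\geq1$ and $r>2k$, the whole cost is $O(kC_1)$, and \eqref{basiscost} follows from \eqref{recur}.

Now let $r\leq2k$, and put $\Theta=\Gamma/\eta+2kr_*\Gamma_0$. Relation \eqref{recur} gives
\[
r_jC_{j+1}\leq\frac K\eta(r_jC_j+\Theta).
\]
Whenever \eqref{shrink} holds, the factor $1/\eta$ cancels, and we obtain
\[
r_{j+1}C_{j+1}\leq4K(r_jC_j+\Theta).
\]
By induction, $r_jC_j+\Theta\leq(5K)^j\Theta$ for every $j$ with $k_j>0$. Summing over the levels and adding \eqref{last}, we bound the total cost by
\[
(5K)^{L+1}(\ell/\eta)^{O(1)}(\Gamma+k\Gamma_0).
\]
By \eqref{eta} and \eqref{levels}, this is \eqref{basiscost}.
\end{proof}

\begin{remark}
The cancellation requires the cost in \Cref{lem:level} to be linear in $C/\eta$. Any higher power of $1/\eta$ there would lose a power of $k$. The density $r_*$ of the test matrices is harmless, because it enters \eqref{recur} additively. Balancing the depth of a recursion against a polylogarithmic loss per level, as in \eqref{eta}, is familiar from recursive preconditioning \cite{st}.
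\end{remark}

\section{Computing invariant subspaces without a spectral gap}\label{sec:inv}
In this section, $H$ is any symmetric matrix of order $N\geq2$ with $\|H\|\leq1$ that has a routine of accuracy $\tau$ and cost $O(T)$, where $T\geq N$. Let $\cN(\mathcal{I})$ be the number of its eigenvalues in an interval $\mathcal{I}$, counted with multiplicity. Fix a power of two $h\leq1$ of order $\varepsilon$, and put $w_j=2^{-j}h$. For $\Lambda\geq1/h$, we call $t$ a \emph{$\Lambda$-cut} if
\begin{equation}\label{cut}
\cN([t-w_j,t+w_j])\leq\Lambda w_j,\qquad j=0,1,2,\ldots.
\end{equation}
In particular, a cut is not an eigenvalue. Random splitting points are a standard way to avoid eigenvalues \cite{bgks,mnsuw}. Here we need one point that is good on all scales, together with a known $\Lambda$.

\begin{lemma}\label{lem:cut}
Let $x$ be a multiple of $h$, and let $p_x=1+\cN([x-6h,x+6h])$. At cost $\Ot(p_xT/h)$, we are likely to find a number $\Lambda=\Ot(p_x/h)$ and a $\Lambda$-cut $t\in[x-h,x+h)$.
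\end{lemma}

\begin{proof}
The matrix $G_{t,w}=\psi_{t-2w,t-w}(H)-\psi_{t+w,t+2w}(H)$ has a routine of cost $\Ot(T/w)$, and
\[
\cN([t-w,t+w])\leq\tr G_{t,w}\leq\cN([t-2w,t+2w]).
\]
Apply \Cref{lem:trace}(i) to $G_{x,3h}$, and let $\theta$ be the larger of the result and $1$. Then $\cN([x-3h,x+3h])\leq\theta\leq2p_x$. Let $J$ be the least positive integer with $2^J\geq80\theta(J+1)$, and put $\Lambda=2^{J-1}/h$. We have $J=O(\ell)$, $\Lambda=\Ot(p_x/h)$ and $\Lambda w_J=\frac12$.

Draw $t$ uniformly from the multiples of $w_J$ in $[x-h,x+h)$. For $0\leq j\leq J$, compute an estimate $\theta_j$ of $\tr G_{t,w_j}$ by \Cref{lem:trace}(i), and accept $t$ if $\theta_j\leq\Lambda w_j$ for all these $j$. One trial costs $\Ot(\Lambda T)$. An accepted $t$ satisfies \eqref{cut} for $j\leq J$. The count for $j=J$ is then zero, so \eqref{cut} also holds for $j>J$.

Let $n_j=\cN([t-2w_j,t+2w_j])$. There are $2h/w_J$ candidates for $t$, and an eigenvalue is within $2w_j$ of at most $5w_j/w_J$ of them. Thus $\mathbb{E}n_j\leq5\theta w_j/(2h)$. By Markov's inequality, the probability that $n_j>\Lambda w_j/8$ for some $j\leq J$ is at most $20\theta(J+1)/(\Lambda h)\leq\frac12$. If there is no such $j$, then $\theta_j\leq\Lambda w_j/4+\frac38\leq\Lambda w_j$ for all $j\leq J$, and $t$ is accepted. Hence $O(\nu)$ trials suffice.
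\end{proof}

\begin{lemma}\label{lem:window}
Let $\alpha$ and $\beta$ be $\Lambda$-cuts with $\beta-\alpha\geq2h$ and $\Lambda\leq e^{O(\ell)}$. The invariant subspace of $H$ associated with $(\alpha,\beta)$ has a graded family with costs
\[
\Gamma=\Ot(\Lambda T),\qquad\Gamma_0=\Ot(T/h).
\]
Its dimension $r$ is likely to be found exactly at cost $\Ot((\Lambda+r/h)T)$.
\end{lemma}

\begin{proof}
Let $P$ be the spectral projector, and define
\[
\Phi_j=\psi_{\alpha+w_j/2,\,\alpha+w_j}(H)-\psi_{\beta-w_j,\,\beta-w_j/2}(H).
\]
The routine for $\Phi_j$ costs $\Ot(T/w_j)$. The filter of $\Phi_{j+1}$ equals one wherever that of $\Phi_j$ is nonzero. Together with \eqref{cut}, this gives
\begin{equation}\label{nested}
0\preceq\Phi_j\preceq\Phi_{j+1}\preceq P,\qquad\rank(P-\Phi_j)\leq2\Lambda w_j.
\end{equation}
Given $\Delta$, take $F=\Phi_j$ for the least $j\geq0$ with $2\Lambda w_j\leq\Delta$. Then $1/w_j\leq4\Lambda/\Delta+1/h$, which proves the first assertion.

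Let $J=O(\ell)$ be least with $2\Lambda w_J<1$. Then
\[
P=\Phi_0+\sum_{j=0}^{J-1}(\Phi_{j+1}-\Phi_j).
\]
By \eqref{nested}, each term lies between $0$ and $I$. Estimate its trace to within $1/(3J+3)$ by \Cref{lem:trace}(ii), add the results, and round to the nearest integer. The first term costs $\Ot((1+r)T/h)$. The $j$th difference has trace at most $2\Lambda w_j$, so it costs $\Ot((1+\Lambda w_j)T/w_j)=\Ot(\Lambda T)$.
\end{proof}

The telescoping sum is a multilevel trace estimator in the sense of \cite{ht}. We can now state our first main result.

\begin{theorem}\label{thm:invariant}
Let $[a,b]\subset[-1,1]$ and $p=1+\cN([a-\varepsilon,b+\varepsilon])$. There is a randomized algorithm that, without knowing $p$ and with probability at least $1-\delta$, uses $\chi_p\,pT/\varepsilon$ bit operations and returns
\begin{enumerate}
\item[\rm(i)] points $\alpha\in(a-\varepsilon,a)$ and $\beta\in(b,b+\varepsilon)$ that are not eigenvalues of $H$;
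\item[\rm(ii)] the exact number $r$ of eigenvalues in $(\alpha,\beta)$;
\item[\rm(iii)] a matrix $\hat Q\in\mathbb{R}^{N\times r}$ with $\|\hat Q-Q\|\leq\delta$, where the columns of $Q$ are an orthonormal basis of the invariant subspace of $H$ associated with $(\alpha,\beta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $h\in(\varepsilon/32,\varepsilon/16]$. Apply \Cref{lem:cut} at a multiple of $h$ in $[a-3h,a-2h]$ and at one in $[b+2h,b+3h]$. In both cases $p_x\leq p$. This gives the cuts $\alpha$ and $\beta$, and the larger of their two constants is $\Lambda=\Ot(p/h)$. Apply \Cref{lem:window} and, if $r>0$, \Cref{thm:basis} with $k=r<p$.
\end{proof}

\begin{remark}
If $H$ has no eigenvalue outside $[a,b]$ within distance $\varepsilon$ of it, then $Q$ spans exactly the invariant subspace for $[a,b]$. For an orthogonal projector of rank $r\geq1$, we may take $a=b=1$ and $\varepsilon=\frac14$. An orthonormal basis of its range is then obtained to error $\delta$ in $\chi_r\,rT$ bit operations.
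\end{remark}

\section{The multilevel CJ SVDsolver and its complexity}\label{sec:svd}
We now take $H=S_A$, whose positive eigenvalues are the nonzero singular values of $A$. Two cases need separate treatment. First, $\sigma_k$ may lie in a cluster of far more than $k$ singular values, which we cannot afford to count exactly. Second, $\sigma_k$ may be close to zero, where the positive and negative parts of the spectrum of $S_A$ meet.

Let $h\in(\varepsilon/66,\varepsilon/33]$ be a power of two, put $x_l=8lh$, and let $l_*$ be the least index with $x_{l_*}\geq1$. Denote by $t_l$ the $\Lambda_l$-cut that \Cref{lem:cut} finds at $x_l$. A cut is computed only when it is first needed. Set
\[
\Psi_l=\psi_{x_l,x_{l+1}}(S_A),\qquad \bar r=r_*(\tfrac1{16}),\qquad k_*=8k+2\bar r+1=\Ot(k),
\]
and let $\theta_l$ be the estimate of $\tr\Psi_l$ from \Cref{lem:trace}(i). Since $\Psi_{l_*}=0$, we have $\theta_{l_*}\leq k_*$. \Cref{alg:svd} is the resulting solver.

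\begin{algorithm}
\caption{The multilevel CJ SVDsolver.}\label{alg:svd}
\begin{algorithmic}[1]
\REQUIRE{Routines for $A$ and $A^T$, and $k,\varepsilon,\delta$.}
\ENSURE{$(\hat\Sigma,\hat U,\hat V)$ satisfying \eqref{problem}.}
\STATE{If $\theta_0\leq k_*$, set $i=0$. Otherwise find by bisection an $i\in[1,l_*]$ with $\theta_i\leq k_*<\theta_{i-1}$. Set $t=t_{i+2}$.}
\STATE{Find the nonempty slices $(t_l,t_{l+1})$, $i+2\leq l\leq l_*+2$, and their exact eigenvalue counts. Let $p$ be the sum of the counts.}
\STATE{Going through these slices from the right, compute orthonormal bases of their invariant subspaces by \Cref{alg:frame}. Stop at $\min\{p,k\}$ vectors.}
\STATE{If $p<k$ and $i\geq2$, compute $k-p$ orthonormal vectors in the invariant subspace for the additional slice $(x_{i-2},t)$ by \Cref{lem:level}.}
\STATE{For each computed vector $[y^T,z^T]^T$ with $y\in\mathbb{R}^n$, output $(\hat\sigma,\sqrt2z,\sqrt2y)$, where $\hat\sigma$ is the left end of its slice.}
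\STATE{If $p<k$ and $i\leq1$, extend the left and right vectors separately to $k$ orthonormal vectors by \Cref{alg:frame}, and give the new pairs the value $\hat\sigma=0$.}
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:svd}
Let $\|A\|\leq1$, $1\leq k\leq n$ and $\varepsilon,\delta\in(0,\frac14]$. With probability at least $1-\delta$, \Cref{alg:svd} solves problem \eqref{problem} in $\chi_k\,kT/\varepsilon$ bit operations, using words of $O(\ell^2)$ bits. Moreover, with $\sigma_{n+1}=0$,
\begin{equation}\label{lra}
0\leq\sigma_j-\hat\sigma_j\leq\varepsilon\quad(j=1,\ldots,k),\qquad
\|A-U\hat\Sigma V^T\|\leq\sigma_{k+1}+\varepsilon.
\end{equation}
\end{theorem}

\begin{proof}
We first implement the steps and bound their costs. Step 1 uses $O(\ell)$ trace estimates, each of cost $\Ot(T/h)$. It ensures that
\begin{equation}\label{few}
\cN([x_{i+1},\infty))\leq\tr\Psi_i\leq k_*.
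\end{equation}
For $l\geq i+2$, the interval $[x_l-6h,x_l+6h]$ lies to the right of $x_{i+1}$, and a point belongs to at most two of these intervals. By \Cref{lem:cut} and \eqref{few}, any $\Ot(k)$ of the cuts with $l\geq i+2$ therefore satisfy
\begin{equation}\label{sumlambda}
\sum_l\Lambda_l=\Ot(k/h),
\end{equation}
and they are found at a total cost of $\Ot(kT/h)$. The distance between consecutive cuts lies between $6h$ and $10h$.

In step 2, begin with the interval $(t_{i+2},t_{l_*+3})$, which contains all eigenvalues larger than $t$. Count its eigenvalues by \Cref{lem:window}. Discard it if it is empty; otherwise halve its index range and continue until single slices remain. There are $O(\ell)$ rounds. By \eqref{few}, each round examines at most $2k_*$ disjoint intervals containing at most $k_*$ eigenvalues in all. By \eqref{sumlambda}, step 2 costs $\Ot(kT/h)$. \Cref{lem:window}, \Cref{thm:basis} and \eqref{sumlambda} then bound the cost of step 3 by $\chi_k\,kT/h$.

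In step 4, the inequality $\theta_{i-1}>k_*$ gives $\cN((x_{i-1},\infty))\geq\tr\Psi_{i-1}\geq(k_*-1)/2$. Let $w$ be the largest $w_j$ with $\Lambda_{i+2}w_j\leq k$, and put
\[
M=\psi_{x_{i-2},x_{i-1}}(S_A)-\psi_{t-w,\,t-w/2}(S_A).
\]
By \eqref{sumlambda}, we have $1/w=\Ot(1/h)$, so $M$ has a routine of cost $\Ot(T/h)$. The range of $M$ lies in the invariant subspace for $(x_{i-2},t)$, and its filter equals one on $[x_{i-1},t-w]$. Fewer than $k$ eigenvalues exceed $t$, and at most $k$ lie in $[t-w,t]$. Hence
\[
\mu=\|M\|_F^2\geq\frac{k_*-1}2-2k=2k+\bar r.
\]
\Cref{lem:trace}(i), applied to $M^2$, gives a number $r$ with $\mu\leq r\leq3\mu$. Thus \Cref{lem:level} applies with $\eta=\frac1{16}$ and $s=k-p$, and step 4 costs $\Ot(kT/h)$.

In step 6, we have $15h\leq t\leq25h\leq\varepsilon$. The spectrum of $S_A$ is symmetric, so $-t$ is a $\Lambda_{i+2}$-cut as well. The spectral projector for $(-t,t)$ is $P=\diag(P_V,P_U)$. Here $P_V$ and $P_U$ project onto the orthogonal complements of the right and left singular vectors with $\sigma>t$, and they have the known ranks $n-p$ and $m-p$. If $F$ satisfies \eqref{graded} for $P$, then its diagonal blocks satisfy \eqref{graded} for $P_V$ and $P_U$. \Cref{lem:window} and \Cref{thm:basis} therefore supply $k-p$ orthonormal vectors in each complement at cost $\chi_k\,kT/h$. This proves the complexity bound.

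It remains to construct $E$. In an SVD of $A$, replace every singular value that lies in a slice of step 2 or step 4 by the left end of that slice. If step 6 is executed, also replace every singular value below $t$ by zero. Call the resulting matrix $A+E$. All these intervals have length at most $33h\leq\varepsilon$. Thus $\|E\|\leq\varepsilon$, no singular value increases, and their order is preserved.

Consider one slice $\mathcal{I}\subset(0,\infty)$ with left end $\hat\sigma$, and let $U_{\mathcal{I}}$ and $V_{\mathcal{I}}$ contain the corresponding singular vectors of $A$. The exact vectors represented by the output for this slice are the columns of
\begin{equation}\label{split}
\frac1{\sqrt2}\begin{bmatrix}V_{\mathcal{I}}\\U_{\mathcal{I}}\end{bmatrix}G
\end{equation}
for some column orthonormal $G$. Step 5 turns them into $V_{\mathcal{I}}G$ and $U_{\mathcal{I}}G$. Both matrices are column orthonormal, and
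\[
(A+E)V_{\mathcal{I}}G=\hat\sigma U_{\mathcal{I}}G,\qquad (A+E)^TU_{\mathcal{I}}G=\hat\sigma V_{\mathcal{I}}G.
\]
Different slices give orthogonal left vectors and orthogonal right vectors. The vectors from step 6 are orthogonal to all of these and lie in the null spaces of $A+E$ and its transpose. Each slice is exhausted before a lower one is used, so the $k$ triplets are dominant triplets of $A+E$. Every vector is computed to within $\delta/(2N)$ before the scaling by $\sqrt2$, which gives $\|\hat U-U\|\leq\delta$ and $\|\hat V-V\|\leq\delta$. Finally, \eqref{lra} follows from the construction of $E$ and from $\|A+E-U\hat\Sigma V^T\|=\sigma_{k+1}(A+E)\leq\sigma_{k+1}$.
\end{proof}

\begin{remark}
The splitting \eqref{split} allows us to omit the Rayleigh--Ritz projection. If the left vectors were instead formed as $AV_{\mathcal{I}}G/\hat\sigma$, their loss of orthogonality could be of order $\varepsilon/\hat\sigma$. This parallels the weakness of the cross-product solver that Jia and Zhang \cite{jz} identified for small singular values.
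\end{remark}

\begin{corollary}\label{cor:full}
Let $A$ be $n\times n$ with $\|A\|\leq1$ and $n^{1+o(1)}$ nonzero entries, and let $\delta=n^{-O(1)}$ and $\varepsilon\geq n^{-O(1)}$. With probability at least $1-\delta$, a complete SVD with backward error $\varepsilon$ and factors within $\delta$ of orthogonal matrices can be computed in $n^{2+o(1)}/\varepsilon$ bit operations. If $A$ is symmetric, the same holds for its eigendecomposition.
\end{corollary}

\begin{proof}
Take $k=n$ in \Cref{thm:svd}. For symmetric $A$, apply the theorem to $(A+2I)/3$ with backward error $\varepsilon/3$. This matrix is positive definite with eigenvalues at least $\frac13$. Hence step 6 is not executed, and $U_{\mathcal{I}}=V_{\mathcal{I}}$ in \eqref{split}. Thus $U=V$ and $\|A-V(3\hat\Sigma-2I)V^T\|\leq\varepsilon$.
\end{proof}

\section{A comparison with earlier SVDsolvers}\label{sec:comp}
\Cref{tab:cost} lists the costs with polylogarithmic factors omitted. The dense work in its second and third rows can be reduced by fast matrix multiplication. For $m=n$ and $k$ proportional to $n$, however, it still includes the orthogonalization of a dense block with about $n$ columns, for which the known bound is $n^{\omega+o(1)}$. Our bound does not involve $\omega$, and it holds for any matrix that admits fast matrix-vector products.

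\begin{table}[htbp]
\centering
\resizebox{\textwidth}{!}{
\begin{tabular}{|l|l|l|l|}
\hline
Solver & Cost & Meaning of $\varepsilon$ & Model\\
\hline
Dense, $m=n$ \cite{bgks,shah,sml} & $n^{\omega+o(1)}$ & backward or subspace error & bit\\
Block Krylov \cite{mm} & $kT/\sqrt\varepsilon+Nk^2/\varepsilon+k^3/\varepsilon^{3/2}$ & relative low rank error & exact\\
LazySVD \cite{al,kw} & $kT/\sqrt\varepsilon+N\,\mathrm{poly}(k)$ & relative low rank error & bit\\
\Cref{alg:svd} & $k^{1+o(1)}T/\varepsilon$ & backward error & bit\\
\hline
\end{tabular}}
\caption{Costs of computing $k$ singular triplets or the corresponding subspace.}\label{tab:cost}
\end{table}

The improvement is in the dependence on $k$, and it has a price in $\varepsilon$. The Krylov solvers have the factor $\varepsilon^{-1/2}$ and guarantee the error $(1+\varepsilon)\sigma_{k+1}$, whereas \eqref{lra} is additive. They remain preferable for small $k$. The dense solvers depend only polylogarithmically on $1/\varepsilon$, so \Cref{cor:full} improves on them when $\varepsilon\geq n^{-c}$ with $c<\omega-2$. We do not obtain an almost quadratic SVD with polynomially small backward error. High accuracy at polylogarithmic cost is obtained for the orthogonality in \Cref{thm:svd} and for the subspace in \Cref{thm:invariant}.

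These bounds are asymptotic. The threshold $r_*$ is large, we have not optimized the logarithmic factors, and we make no claim about practical running times.

\section{Conclusions}\label{sec:concl}
We have shown that $k$ dominant singular triplets can be computed with backward error $\varepsilon$ for the bit complexity of about $k^{1+o(1)}/\varepsilon$ matrix-vector products, including the work of making the vectors orthonormal. The same cost per vector gives highly accurate orthonormal bases of interior invariant subspaces. Neither result assumes a gap. For sparse matrices and fixed $\varepsilon$, the costs match the size of the output up to a subpolynomial factor, and the complete SVD has exponent two.

The solver uses Chebyshev--Jackson projectors of augmented matrices both to filter and to orthonormalize, and it applies the expensive projectors to only a few vectors. Whether an almost quadratic bound for the complete sparse SVD is possible with polylogarithmic dependence on $1/\varepsilon$ remains open.

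\begin{thebibliography}{99}

\bibitem{al} Z. Allen-Zhu and Y. Li, \emph{LazySVD: Even faster SVD decomposition yet without agonizing pain}, in Proc. NeurIPS, 2016.

\bibitem{bgks} J. Banks, J. Garza-Vargas, A. Kulkarni, and N. Srivastava, \emph{Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time}, Found. Comput. Math., 23 (2023).

\bibitem{bvh} T. Brailovskaya and R. van Handel, \emph{Universality and sharp matrix concentration inequalities}, Geom. Funct. Anal., 34 (2024); arXiv:2201.05142.

\bibitem{cddr} S. Chenakkod, M. Derezi\'nski, X. Dong, and M. Rudelson, \emph{Optimal embedding dimension for sparse subspace embeddings}, in Proc. STOC, 2024.

\bibitem{dgjsv} I. Diakonikolas, P. Gopalan, R. Jaiswal, R. A. Servedio, and E. Viola, \emph{Bounded independence fools halfspaces}, SIAM J. Comput., 39 (2010).

\bibitem{fmms} R. Frostig, C. Musco, C. Musco, and A. Sidford, \emph{Principal component projection without principal component analysis}, in Proc. ICML, 2016.

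\bibitem{gslw} A. Gily\'en, Y. Su, G. H. Low, and N. Wiebe, \emph{Quantum singular value transformation and beyond}, in Proc. STOC, 2019.

\bibitem{gordon} Y. Gordon, \emph{Some inequalities for Gaussian processes and applications}, Israel J. Math., 50 (1985).

\bibitem{hmt} N. Halko, P.-G. Martinsson, and J. A. Tropp, \emph{Finding structure with randomness: Probabilistic algorithms for constructing approximate matrix decompositions}, SIAM Rev., 53 (2011).

\bibitem{ht} E. Hallman and D. Troester, \emph{A multilevel approach to stochastic trace estimation}, Linear Algebra Appl., 638 (2022).

\bibitem{higham} N. J. Higham, \emph{Functions of Matrices: Theory and Computation}, SIAM, Philadelphia, 2008.

\bibitem{hutch} M. F. Hutchinson, \emph{A stochastic estimator of the trace of the influence matrix for Laplacian smoothing splines}, Comm. Statist. Simulation Comput., 18 (1989).

\bibitem{jz} Z. Jia and K. Zhang, \emph{An augmented matrix-based CJ-FEAST SVDsolver for computing a partial singular value decomposition with the singular values in a given interval}, arXiv:2301.06280, 2023.

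\bibitem{kw} P. Kacham and D. P. Woodruff, \emph{Faster algorithms for Schatten-$p$ low rank approximation}, arXiv:2407.11959, 2024.

\bibitem{kelner} J. A. Kelner, \emph{Solving linear systems in $\widetilde O(mn\log\frac{\kappa}{\epsilon})$ bit operations}, arXiv:2609.38101, 2026.

\bibitem{mcweeny} R. McWeeny, \emph{Some recent advances in density matrix theory}, Rev. Modern Phys., 32 (1960).

\bibitem{mm} C. Musco and C. Musco, \emph{Randomized block Krylov methods for stronger and faster approximate singular value decomposition}, in Proc. NeurIPS, 2015.

\bibitem{mnsuw} C. Musco, P. Netrapalli, A. Sidford, S. Ubaru, and D. P. Woodruff, \emph{Spectrum approximation beyond fast matrix multiplication: Algorithms and hardness}, in Proc. ITCS, 2018.

\bibitem{omega} OpenAI, \emph{An upper bound of $9/4$ for the matrix multiplication exponent}, preprint, github.com/openai/math, 2026.

\bibitem{pv} R. Peng and S. Vempala, \emph{Solving sparse linear systems faster than matrix multiplication}, in Proc. SODA, 2021.

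\bibitem{scs} G. Schofield, J. R. Chelikowsky, and Y. Saad, \emph{A spectrum slicing method for the Kohn--Sham problem}, Comput. Phys. Commun., 183 (2012).

\bibitem{shah} R. Shah, \emph{Fast Hermitian diagonalization with nearly optimal precision}, in Proc. SODA, 2025.

\bibitem{sml} A. Sobczyk, M. Mladenovi\'c, and M. Luisier, \emph{Invariant subspaces and PCA in nearly matrix multiplication time}, in Proc. NeurIPS, 2024; arXiv:2311.10459.

\bibitem{st} D. A. Spielman and S.-H. Teng, \emph{Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems}, in Proc. STOC, 2004.

\bibitem{kpm} A. Wei{\ss}e, G. Wellein, A. Alvermann, and H. Fehske, \emph{The kernel polynomial method}, Rev. Modern Phys., 78 (2006).

\bibitem{xu} T. Xu, Z. Zhang, J. Chen, Y. Saad, and Y. Xi, \emph{Mixed precision orthogonalization-free projection methods for eigenvalue and singular value problems}, arXiv:2505.00281, 2025.

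\end{thebibliography}

\end{document}
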